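\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.2in]{geometry}
\usepackage{enumerate}
\numberwithin{equation}{section}

\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[theo]{Definition}
\newtheorem{rem}[theo]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\IH}{\mathbb{H}}
\newcommand{\V}{\mathcal{V}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{The gap between complexity and volume of closed hyperbolic 3-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Thurston's inequality says that a closed hyperbolic 3-manifold triangulated by $n$ tetrahedra has volume less than $v_3n$, where $v_3$ is the volume of the regular ideal tetrahedron. In this article we determine the order of the smallest possible gap. The largest volume of such a manifold is $v_3n-\Theta(\log n)$, and the same is true for integral fundamental cycles with $n$ simplices. For simplicial complexes the answer is $v_3n-\Theta(\sqrt n\log n)$. As a consequence, the largest volume of a compact right-angled polyhedron with at most $V$ vertices is $\frac58v_3V-\Theta(\log V)$.

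The upper bounds come from an inequality for cycles of ideal triangles, which we apply to the link of each vertex. The examples come from a polyhedron whose volume is known exactly. We open three of its dihedral angles from $\pi/3$ to $2\pi/5$, and control the loss of volume by an a priori bound for three edge lengths along the deformation.
\end{abstract}
\maketitle

\section{Introduction}

The basic lower bound for the number of tetrahedra in a triangulation of a hyperbolic 3-manifold comes from its volume. Let $v_3=1.0149\ldots$ be the volume of the regular ideal tetrahedron. By the straightening argument of Gromov and Thurston \cite[Chapter 6]{Th}, a closed hyperbolic 3-manifold $M$ triangulated by $n$ tetrahedra satisfies
\begin{equation}\label{eq:thurston}
\vol(M)<v_3n.
\end{equation}
For ideal triangulations of cusped manifolds, equality is possible and occurs infinitely often \cite{An}. For closed manifolds it has been unknown, as far as we are aware, whether $v_3n-\vol(M)$ must tend to infinity with $n$, and how small it can be. In this paper we settle both questions.

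\begin{theo}\label{mainthm}
There are constants $a,b>0$ such that the following hold for all sufficiently large $n$.
\begin{enumerate}[(i)]
\item Both $\V(n)$ and $\V_{\Z}(n)$ lie between $v_3n-b\log n$ and $v_3n-a\log n$.
\item $\V_s(n)$ lies between $v_3n-b\sqrt n\log n$ and $v_3n-a\sqrt n\log n$.
\end{enumerate}
\end{theo}

Here a \emph{triangulation} is a presentation of $M$ by finitely many tetrahedra with faces glued in pairs, and the \emph{complexity} $c(M)$ is the least number of tetrahedra in a triangulation. The \emph{integral simplicial volume} $\|M\|_{\Z}$ is the least number of singular simplices, counted with multiplicity, in an integral fundamental cycle. We write $\V(n)$ and $\V_{\Z}(n)$ for the supremum of the volumes of closed oriented hyperbolic 3-manifolds with $c(M)\le n$ and with $\|M\|_{\Z}\le n$, respectively. The number $\V_s(n)$ is defined in the same way, using triangulations with at most $n$ tetrahedra that are simplicial complexes.

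\begin{rem}
By passing to the orientation double cover, the upper bounds for triangulations extend to non-orientable manifolds with a smaller constant. Our constants are not optimal, and we do not determine the best coefficients in Theorem \ref{mainthm}.
\end{rem}

The corresponding question in the other dimensions is understood. Let $\|M\|$ be the simplicial volume, which equals $\vol(M)/v_3$ for a closed hyperbolic 3-manifold. For a closed orientable hyperbolic surface, the least number of triangles exceeds the simplicial volume by exactly $2$. In each dimension at least four, Francaviglia--Frigerio--Martelli \cite{FFM} proved that the gap is at least a fixed multiple of the volume, both for triangulations and for integral cycles. In dimension three they found closed hyperbolic manifolds for which the ratio of the \emph{stable} complexity to $\|M\|$ tends to $1$. Stable complexity is an infimum over all finite covers, and their theorem gives no rate in terms of the volume of the cover. For the complexity itself, bounds up to a constant factor were obtained for L\"obell and Fibonacci manifolds by Matveev--Petronio--Vesnin \cite{MPV}, and for surface bundles with a fixed fibre by Lackenby--Purcell \cite{LP}. Our results give a family whose complexity is known up to a logarithmic additive error.

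\begin{cor}\label{cor:gap}
There is $a'>0$ such that every closed oriented hyperbolic 3-manifold satisfies
\[
\min\{c(M),\|M\|_{\Z}\}\ \ge\ \|M\|+a'\log(1+\|M\|).
\]
For each $K$, only finitely many such manifolds have $c(M)\le\|M\|+K$. On the other hand, there are closed oriented hyperbolic 3-manifolds $M_N$ for which $\|M_N\|$, $\|M_N\|_{\Z}$ and $c(M_N)$ are all equal to $100N^2-O(\log N)$.
\end{cor}

Atkinson \cite{At} proved that a compact right-angled hyperbolic polyhedron with $V$ vertices has volume less than $\frac58v_3(V-10)$, and that the coefficient $\frac58v_3$ is sharp. The later improvements in \cite{EV,ABEV} change the additive constant or take large faces into account. We obtain the order of the second term.

\begin{cor}\label{cor:poly}
The largest volume of a compact right-angled polyhedron in $\IH^3$ with at most $V$ vertices is $\frac58v_3V-\Theta(\log V)$.
\end{cor}

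A logarithmic loss of volume appears already in the work of Sleator--Tarjan--Thurston \cite{STT} on rotation distance. They subdivide the faces of an icosahedron to obtain ideal polyhedra whose volume is within a logarithmic term of the trivial bound. See also \cite[Section 6]{Ran}, where such polyhedra are glued along faces to reach all large numbers of vertices. We use both of these ideas, together with Atkinson's idea of approaching the constant $\frac58v_3$ by right-angled polyhedra with mostly hexagonal faces. The passage from polyhedra to manifolds is the colouring construction of Vesnin \cite{Ve} and Davis--Januszkiewicz \cite{DJ}.

We now outline the proof. For the upper bounds, we send the vertices of the triangulation equivariantly to the sphere at infinity. The link of a vertex becomes a closed surface made of ideal triangles, and the signed volume of a cone over this surface does not depend on the apex. A triangle, however, spans a nearly regular tetrahedron with two different apexes only if it is small compared with its distance from one of them (Lemma \ref{lem:compare}). Comparing two apexes scale by scale, we show that a link with $m$ triangles loses a volume of order $\log m$ (Theorem \ref{thm:cycle}). No assumption is made on the genus of the link or on the orientations of the straightened tetrahedra.

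For the lower bounds, we start from a polyhedron $Q_N(\pi/3)$ with one ideal vertex and volume exactly $\frac58v_3N^2$. When the three dihedral angles at this vertex are opened to $2\pi/5$, twenty copies fit together to form a compact right-angled polyhedron. By the Schl\"afli formula, the volume lost is an integral of three edge lengths. Proposition \ref{prop:length} bounds these lengths by a length--area argument of the kind used for circle packings in \cite{HS}. Finally, eight copies of the right-angled polyhedron form a closed manifold, whose dual cubulation we cut into five tetrahedra per cube.

The paper is organized as follows. In Section \ref{sec:tet} we recall the volume cocycle and prove the comparison lemma. In Section \ref{sec:cycles} we prove the inequality for ideal cycles and apply it to vertex links. In Section \ref{sec:poly} we study the deformed polyhedra, and in Section \ref{sec:mfd} we construct the triangulated manifolds. In Section \ref{sec:proof} we prove Theorem \ref{mainthm} and its corollaries. Throughout, $C$ denotes a positive absolute constant that may change from line to line.

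\section{Possibly degenerate ideal tetrahedra}\label{sec:tet}

\subsection{The volume cocycle}
For $x_0,\dots,x_3\in\overline{\IH^3}$, let $\vol(x_0,\dots,x_3)$ be the signed volume of their convex hull. It is zero if the points are coplanar, and in particular if two of them coincide. This function is alternating, invariant under orientation-preserving isometries, and bounded in absolute value by $v_3$. It satisfies
\begin{equation}\label{eq:cocycle}
\sum_{j=0}^4(-1)^j\vol(x_0,\dots,\widehat{x_j},\dots,x_4)=0,
\end{equation}
because in the Klein model the corresponding signed indicator functions add up to zero almost everywhere.

\begin{lem}\label{lem:straight}
Let $M=\IH^3/\Gamma$ be closed and oriented, and let $\varphi:\IH^3\to\overline{\IH^3}$ be a $\Gamma$-equivariant map, not necessarily continuous. Let $\sum_i\eta_i\sigma_i$ be a real fundamental cycle, and let $x_{i0},\dots,x_{i3}$ be the vertices of a lift of $\sigma_i$. Then
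\[
\vol(M)=\sum_i\eta_i\vol\big(\varphi(x_{i0}),\dots,\varphi(x_{i3})\big).
\]
The same formula holds with $\eta_i=1$ if the $\sigma_i$ are positively oriented parametrizations of the tetrahedra of a triangulation.
\end{lem}

\begin{proof}
For $\varphi=\mathrm{id}$ this is the straightening formula of \cite[Chapter 6]{Th}. By \eqref{eq:cocycle}, the cochains defined by $\varphi$ and by $\mathrm{id}$ differ, up to sign, by the coboundary of the invariant cochain
\[
(x_0,x_1,x_2)\longmapsto\sum_{j=0}^2(-1)^j\vol\big(x_0,\dots,x_j,\varphi(x_j),\dots,\varphi(x_2)\big).
\]
So they agree on cycles. For a triangulation, the alternating average over the $24$ orderings of each tetrahedron is a real fundamental cycle \cite[Section 1]{FFM}. The last assertion follows because $\vol$ is alternating.
\end{proof}

\subsection{Comparison of two apexes}
Identify $\partial\IH^3$ with $\widehat\C$. We orient $\IH^3$ so that $\vol(\infty,p_1,p_2,p_3)>0$ when $p_1,p_2,p_3\in\C$ form a counterclockwise triangle. For a triple $\Delta=(p_1,p_2,p_3)$ and a point $q\in\widehat\C$, put
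\[
\delta(q,\Delta)=v_3-\vol(q,p_1,p_2,p_3)\ge0.
\]
If the $p_j$ are distinct points of $\C$, the \emph{shape} of $\Delta$ is $\zeta=(p_3-p_1)/(p_2-p_1)$. The volume $\vol(\infty,p_1,p_2,p_3)$ is a function of $\zeta$ that extends continuously to $\widehat\C$. For $\operatorname{Im}\zeta>0$ it is the sum of the values of the Lobachevsky function at the three angles of the triangle. It attains the value $v_3$ only at $\omega=e^{i\pi/3}$ \cite[Chapter 7]{Th}. This maximum is nondegenerate, since the second derivative of the Lobachevsky function at $\theta$ is $-\cot\theta$. Hence there is $\varepsilon_0\in(0,1)$ with
\begin{equation}\label{eq:quad}
\delta(\infty,\Delta)\ge\varepsilon_0\min\{1,|\zeta-\omega|^2\}.
\end{equation}

\begin{lem}\label{lem:compare}
Let $\Delta$ be a triple of distinct points of $\C$, and let $q\in\C$. Let $s$ be the diameter of the Euclidean triangle spanned by $\Delta$, and let $d$ be its distance from $q$. Then
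\[
\delta(\infty,\Delta)+\delta(q,\Delta)\ge\frac{\varepsilon_0}{8}\Big(\frac{s}{s+d}\Big)^2.
\]
\end{lem}

\begin{proof}
If $q$ is a vertex of $\Delta$, then $\delta(q,\Delta)=v_3$ and we are done. Otherwise, relabel cyclically so that $|p_2-p_3|=s$. The map $z\mapsto1/(z-q)$ sends $q$ to $\infty$, and sends $\Delta$ to a triple of shape
\[
\zeta'=\zeta\,\frac{p_2-q}{p_3-q}.
\]
If $|\zeta-\omega|$ or $|\zeta'-\omega|$ exceeds $1/2$, the assertion follows from \eqref{eq:quad}. If not, then $|\zeta|\ge1/2$ and
\[
\frac{s}{s+d}\le\frac{|p_2-p_3|}{|p_3-q|}=\frac{|\zeta'-\zeta|}{|\zeta|}\le2\big(|\zeta-\omega|+|\zeta'-\omega|\big).
\]
Square this inequality and apply \eqref{eq:quad} to both triples.
\end{proof}

\section{Some geometric properties of ideal cycles}\label{sec:cycles}

\subsection{The volume of an ideal cycle}
The \emph{sides} of a triple $(p_1,p_2,p_3)$ are the ordered pairs $(p_1,p_2)$, $(p_2,p_3)$ and $(p_3,p_1)$.

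\begin{defi}[ideal cycle]
An \emph{ideal cycle} of size $m\ge1$ is a list $Z=(\Delta_1,\dots,\Delta_m)$ of triples of points of $\widehat\C$ such that, for all $u\ne v$, the side $(u,v)$ occurs as often as the side $(v,u)$. Its \emph{volume} is $W(Z)=\sum_i\vol(q,\Delta_i)$, where $q\in\widehat\C$.
\end{defi}

Triples may be degenerate or repeated. By \eqref{eq:cocycle}, the difference $\vol(q,\Delta)-\vol(q',\Delta)$ is the sum of $\vol(q,q',u,v)$ over the three sides $(u,v)$ of $\Delta$. So $W(Z)$ does not depend on $q$.

\begin{theo}\label{thm:cycle}
There is $\varepsilon_1>0$ such that every ideal cycle $Z$ of size $m$ satisfies
\[
W(Z)\le v_3m-\varepsilon_1\log(1+m).
\]
\end{theo}

\begin{proof}
Put $E=v_3m-W(Z)$, so that
\begin{equation}\label{eq:E}
E=\sum_i\delta(q,\Delta_i)\qquad\text{for every }q\in\widehat\C.
\end{equation}
After a M\"obius transformation, all points of all triples lie in $\C$. Call $\Delta_i$ \emph{good} if its points are distinct and its shape is within $1/10$ of $\omega$. Call it \emph{bad} otherwise. We regard a good triple as a closed Euclidean triangle. It is counterclockwise, and each of its sides has length at least half its diameter $s_i$.

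Let $K$ be the number of bad triples, and let $Y$ be the set of their points. By \eqref{eq:quad} and \eqref{eq:E},
\begin{equation}\label{eq:K}
K\le100E/\varepsilon_0,\qquad |Y|\le3K.
\end{equation}
For $q\in\C$, define
\[
\Phi(q)=\sum_{\Delta_i\ \mathrm{good}}\Big(\frac{s_i}{s_i+\dist(q,\Delta_i)}\Big)^2.
\]
Lemma \ref{lem:compare} and \eqref{eq:E} give
\begin{equation}\label{eq:Phi}
\Phi(q)\le A:=16E/\varepsilon_0\qquad\text{for every }q\in\C.
\end{equation}

Let $y$ be an interior point of a good triangle $\Delta_i$, and write $r_k=s_k+\dist(y,\Delta_k)$ for each good $\Delta_k$.

\medskip
\noindent\textbf{Claim.} \emph{If $t\ge s_i$ and $\dist(y,Y)>2t$, then the good triangles with $t/2<r_k<3t$ contribute at least $1/4$ to $\Phi(y)$.}
\medskip

Let $B$ be the open disc with centre $y$ and radius $t$. There are two cases.

\emph{Case 1. Some good triangle $\Delta_k$ with $t<s_k\le2t$ meets $B$.} Then $t<r_k<3t$ and $s_k/r_k\ge1/2$, so this triangle alone contributes at least $1/4$.

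\emph{Case 2. There is no such triangle.} Let $G$ be the family of good triangles of diameter at most $t$. It contains $\Delta_i$. Suppose that a side $[u,v]$ of a member of $G$ meets $B$. Then $u$ and $v$ are within $2t$ of $y$, so they do not belong to $Y$. Every triple of $Z$ having $(u,v)$ or $(v,u)$ as a side is therefore good. Such a triple meets $B$ and has diameter at most $2|u-v|\le2t$, so it belongs to $G$ by the assumption of this case.

It follows that in the 1-cycle $\sum_{\Delta_k\in G}\partial\Delta_k$ all sides meeting $B$ cancel. The winding number of this cycle is thus constant on $B$. Away from the sides, this winding number is the number of members of $G$ containing the point, because all of them are counterclockwise. It is positive near $y$. Hence $G$ covers $B$.

Now consider the members of $G$ that meet the annulus $t/2<|z-y|<t$. They satisfy $t/2<r_k<2t$. Since they cover the annulus, $\sum s_k^2\ge3\pi t^2/4$. Their contribution to $\Phi(y)$ is at least $3\pi/16>1/4$. This proves the claim.

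\medskip
Apply the claim with $t=8^js_i$ for $j=0,1,2,\dots$. The intervals $(t/2,3t)$ are disjoint. By \eqref{eq:Phi}, the hypothesis of the claim fails for some $j\le4A$. Therefore $Y$ is nonempty and
\[
\dist(\Delta_i,Y)\le\Lambda s_i,\qquad\text{where }\Lambda=2\cdot8^{4A}.
\]
So every good triangle contributes at least $(1+\Lambda)^{-2}$ to $\Phi(q)$ for some $q\in Y$. Summing \eqref{eq:Phi} over $Y$, we obtain
\begin{equation}\label{eq:count}
m-K\le3KA(1+\Lambda)^2.
\end{equation}
We have also shown that not all triples are good, so $K\ge1$ and $E\ge\varepsilon_0/100$. Together with \eqref{eq:K} and \eqref{eq:count}, this gives $1+m\le e^{CE}$.
\end{proof}

\subsection{Vertex links}
Consider a triangulation of $M$ with tetrahedra $\sigma_1,\dots,\sigma_n$, or an integral fundamental cycle $\sum_{i=1}^n\eta_i\sigma_i$ with $\eta_i=\pm1$. In the first case, parametrize the tetrahedra positively and put $\eta_i=1$. A \emph{corner} is a pair $(i,k)$ with $1\le i\le n$ and $0\le k\le3$, and it lies at the $k$-th vertex of $\sigma_i$. Let $X\subset M$ be the set of vertices, and let $m_x$ be the number of corners at $x\in X$. Then $\sum_xm_x=4n$.

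\begin{theo}\label{thm:vertex}
If $M$ is a closed oriented hyperbolic 3-manifold, then in both cases
\[
\vol(M)\le v_3n-\frac{\varepsilon_1}{4}\sum_{x\in X}\log(1+m_x)\le v_3n-\frac{\varepsilon_1}{4}\log(1+4n).
\]
\end{theo}

\begin{proof}
Since $\Gamma=\pi_1(M)$ acts freely on $\IH^3$, there is an equivariant map $\varphi:\IH^3\to\widehat\C$. Fix a lift $\tilde x$ of each $x\in X$. For a corner $(i,k)$ at $x$, lift $\sigma_i$ so that its $k$-th vertex is $\tilde x$. Take the images under $\varphi$ of the other three vertices, in order, and interchange two of them if $\eta_i(-1)^k=-1$. Call the resulting triple $\Delta_{i,k}$. Then $\vol(\varphi(\tilde x),\Delta_{i,k})$ is the $i$-th summand in Lemma \ref{lem:straight}.

The triples $\Delta_{i,k}$ coming from the corners at $x$ form an ideal cycle $Z_x$ of size $m_x$. Indeed, the sides of $\Delta_{i,k}$ correspond to the three faces of $\sigma_i$ that contain the corner. The faces of the $\sigma_i$ are matched in pairs with opposite induced orientations. For a triangulation this is the gluing, and for an integral cycle such a matching exists because the boundary is zero. Two matched faces, lifted so that corresponding corners lie at $\tilde x$, have the same lift. They therefore give the same side with opposite orientations.

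Each simplex has four corners, so Lemma \ref{lem:straight} gives $\sum_xW(Z_x)=4\vol(M)$. The first inequality now follows from Theorem \ref{thm:cycle}. The second holds because $\prod_x(1+m_x)\ge1+4n$.
\end{proof}

\section{The deformed polyhedra}\label{sec:poly}

\subsection{The polyhedra $Q_N(\alpha)$}
For $N\ge1$, let
\[
T_N=\{v\in\Z_{\ge0}^3: v^1+v^2+v^3=N\}.
\]
Two points are adjacent if one is obtained from the other by adding $1$ to one coordinate and subtracting $1$ from another. This divides an equilateral triangle of side $N$ into $N^2$ \emph{small triangles}. For $p=1,2,3$, the \emph{$p$-th side} is $\{v^p=0\}$, and the opposite \emph{corner} $\nu_p$ is the point with $v^p=N$.

Add three mutually adjacent vertices $w_1,w_2,w_3$, and join $w_p$ to every point of the $p$-th side. The result is a simplicial triangulation of the sphere. Its dual is a trivalent abstract polyhedron, with faces $F_v$ for $v\in T_N$ and three further faces $W_1,W_2,W_3$, which we call \emph{walls}. The walls meet at a vertex $o$. Assign the angle $\alpha$ to the three edges at $o$, and the angle $\pi/2$ to all other edges.

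We use Andreev's theorem in the following form \cite{RHD}. Suppose that a trivalent abstract polyhedron with at least six faces is given angles in $(0,\pi/2]$. Suppose that the angle sum is greater than $\pi$ at each vertex, less than $\pi$ on each prismatic 3-circuit, and less than $2\pi$ on each prismatic 4-circuit. Then there is a compact hyperbolic polyhedron with these angles. It is unique up to an isometry respecting the labels of the faces, and it depends continuously on the angles.

\begin{lem}
For $\pi/3<\alpha\le2\pi/5$, the above angles are realized by a compact polyhedron $Q_N(\alpha)$.
\end{lem}

\begin{proof}
The vertex sums are $3\pi/2$, $\pi+\alpha$ and $3\alpha$, all greater than $\pi$. Every 3-cycle of the triangulation bounds a triangle, so there is no prismatic 3-circuit, and a prismatic 4-circuit has no chord. Every 4-cycle in $T_N$ has a chord.

Consider a 4-cycle $w_p,u,v,u'$ with $u,v,u'\in T_N$. If $v$ is on the $p$-th side, then $w_pv$ is a chord. If not, then $u$ and $u'$ are the two neighbours of $v$ on that side, and $uu'$ is a chord. Thus a chordless 4-cycle contains two of the $w_p$, and they must be consecutive. Its angle sum is at most $3\pi/2+\alpha<2\pi$.
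\end{proof}

For $\alpha=\pi/3$ there is an explicit model. Draw $T_N$ in $\C$ with edges of length $1$. In the upper half-space, let $Q_N(\pi/3)$ be the region over the large triangle and outside the hemispheres of radius $1/\sqrt2$ centred at the points of $T_N$. Adjacent hemispheres are orthogonal, and non-adjacent ones are disjoint. A hemisphere is orthogonal to a vertical wall if its centre lies on that wall, and is disjoint from it otherwise, because $\sqrt3/2>1/\sqrt2$. The hemispheres cover the triangle, because $1/\sqrt3<1/\sqrt2$. So this polyhedron has the prescribed combinatorics and angles, and $o=\infty$ is its only ideal vertex.

The part of $Q_N(\pi/3)$ over a small triangle is a copy of $Q_1(\pi/3)$. Reflecting $Q_1(\pi/3)$ in its three mutually orthogonal hemispheres gives eight copies, which form an ideal cube with all dihedral angles $\pi/3$. Cutting off four alternate vertices divides this cube into five regular ideal tetrahedra. Hence
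\begin{equation}\label{eq:model}
\vol Q_N(\pi/3)=\tfrac58v_3N^2.
\end{equation}

\begin{lem}\label{lem:limit}
We have $\liminf_{\alpha\downarrow\pi/3}\vol Q_N(\alpha)\ge\frac58v_3N^2$.
\end{lem}

\begin{proof}
Let $f$ be the number of faces, so that there are $3f-6$ edges. Consider the map that sends $f$ unit spacelike vectors of Minkowski space to the $3f-6$ inner products indexed by the edges. We show that it is a submersion at the outward normals of $Q_N(\pi/3)$. It suffices to show that the kernel of its differential consists of infinitesimal isometries.

Take a vector in the kernel. The three wall normals are linearly independent, so their first-order variations preserving all inner products form a space of dimension $12-6=6$. A nonzero infinitesimal isometry cannot fix all three normals, since a skew form has even rank. So all these variations come from infinitesimal isometries, and we may assume that the walls are fixed.

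What remains is a variation of the centres and radii of the hemispheres, in which the boundary centres stay on their sides. Let $\psi_v$ be the variation of the logarithm of the radius at $v$. By orthogonality, the length of the edge $uv$ varies by $(\psi_u+\psi_v)/2$. The angle at $v$ in a small triangle $vuu'$ then varies by $(\psi_u+\psi_{u'}-2\psi_v)/(2\sqrt3)$. The total angle at each point of $T_N$ is stationary, so the maximum principle shows that $\psi$ is constant. The three corners are fixed, so $\psi=0$. Then all edge lengths are stationary, and so are all centres. This proves that the map is a submersion.

We can therefore move the planes continuously so that the walls meet at angle $\alpha$, for $\alpha$ near $\pi/3$, while all right angles are preserved. In the Klein model, the closure of $Q_N(\pi/3)$ is a simple Euclidean polytope, so its combinatorial type is unchanged. The vertices other than $o$ stay in $\IH^3$. For $\alpha>\pi/3$ the wall normals have a positive definite Gram matrix, so $o$ also lies in $\IH^3$. By uniqueness, the deformed polyhedron is $Q_N(\alpha)$. Fatou's lemma and \eqref{eq:model} complete the proof.
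\end{proof}

\subsection{The length estimate}
In a polyhedron with non-obtuse dihedral angles, disjoint faces lie in disjoint planes \cite[Section 4]{At}. Each face determines an open half-space on the side away from the polyhedron, and hence an open round disc in $\widehat\C$. Disjoint faces therefore have disjoint discs.

\begin{prop}\label{prop:length}
For $\pi/3<\alpha\le2\pi/5$, each edge of $Q_N(\alpha)$ at $o$ has length
\[
\ell(\alpha)\le C(1+\log N)+\frac12\log\frac1{1-2\cos\alpha}.
\]
\end{prop}

\begin{proof}
By symmetry it is enough to treat the edge $W_1\cap W_2$, which joins $o$ to $F_{\nu_3}$. Place it on the vertical axis over $0$, with its end on $F_{\nu_3}$ at height $1$ and with $o$ at height $e^{\ell}$. The walls $W_1$ and $W_2$ lie over rays $R_1$ and $R_2$, which bound a sector of angle $\alpha$. Let $D_v$ be the disc of the face $F_v$. Then $D_{\nu_3}$ is the unit disc.

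Let $\beta$ be the angle of the face $W_1$ at $o$. The spherical law of cosines gives $\cos\beta=\cos\alpha/(1-\cos\alpha)$, that is, $\tan^2(\beta/2)=1-2\cos\alpha$. The geodesic that leaves $o$ along the edge $W_1\cap W_3$ ends at the point of $R_1$ of modulus $e^L$, where
\begin{equation}\label{eq:L}
L=\ell+\log\tan(\beta/2)=\ell+\tfrac12\log(1-2\cos\alpha).
\end{equation}
This geodesic crosses $F_{\nu_2}$ orthogonally, so its endpoint lies in $D_{\nu_2}$. We must show that $L\le C(1+\log N)$, and we may assume that $L>0$.

\emph{Step 1: the sizes of the discs.} Let $v\ne\nu_3$. If $v$ lies on neither of the first two sides, then $D_v$ is disjoint from the discs of $W_1$ and $W_2$, so it lies in the sector. If $v$ lies on the first side, then $D_v$ is orthogonal to the line of $R_1$ and disjoint from the disc of $W_2$, so it is a Euclidean disc centred on $R_1$. The second side is similar. In each case $D_v$ has a centre $z_v$ and a radius $\rho_v$ with
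\[
\xi_v:=\rho_v/|z_v|\le\sin\alpha\le\sin(2\pi/5).
\]
The range of $\log|z|$ on $D_v$ is thus an interval of length
\begin{equation}\label{eq:range}
\log\frac{1+\xi_v}{1-\xi_v}\le4\xi_v\le4.
\end{equation}

Let $S$ be the set of $v\ne\nu_3$ for which $D_v$ meets $\{1\le|z|\le e^L\}$. These discs lie in the annulus $e^{-4}\le|z|\le e^{L+4}$, which has area $2\pi(L+8)$ in the metric $|dz|/|z|$. In the same metric, $D_v$ has area at least $\pi\xi_v^2/4$. A point lies in at most three of the discs, since at most three points of $T_N$ are mutually adjacent. Therefore
\begin{equation}\label{eq:area}
\sum_{v\in S}\xi_v^2\le24(L+8).
\end{equation}

\emph{Step 2: a family of connected sets.} For $\tau\in[0,1)$, consider the path
\[
j\longmapsto\big(\lfloor j\tau\rfloor,\ j-\lfloor j\tau\rfloor,\ N-j\big),\qquad0\le j\le N,
\]
which starts at $\nu_3$. Let $\gamma_\tau$ be the union of this path and its image under the interchange of the last two coordinates. Along the path, $v^3-v^2$ starts at $N$, decreases by $1$ or $2$ at each step, and ends at a nonpositive value. It therefore takes the value $0$ or $1$ at some point, and that point is equal or adjacent to its image. So $\gamma_\tau$ is connected and contains $\nu_3$ and $\nu_2$.

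Choose $\tau$ uniformly at random, and let $\pi_v$ be the probability that $v\in\gamma_\tau$. The path contains exactly one point of the row $v^3=N-j$. For $j\ge1$, it contains any given point of that row with probability at most $1/j$. The same holds for its image, so
\begin{equation}\label{eq:energy}
\sum_v\pi_v^2\le4\Big(1+\sum_{j=1}^N\frac1j\Big)\le4(2+\log N).
\end{equation}

\emph{Step 3: length and area.} The union of the discs $D_v$ with $v\in\gamma_\tau$ is connected. It contains $0$ and a point of modulus $e^L$. By \eqref{eq:range},
\[
L\le4\sum_{v\in S\cap\gamma_\tau}\xi_v.
\]
Take expectations and use the Cauchy--Schwarz inequality with \eqref{eq:area} and \eqref{eq:energy}. This gives
\[
L^2\le1536\,(2+\log N)(L+8).
\]
Hence $L\le C(1+\log N)$, and the proposition follows from \eqref{eq:L}.
\end{proof}

\begin{cor}\label{cor:volQ}
We have $\vol Q_N(2\pi/5)\ge\frac58v_3N^2-C(1+\log N)$.
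\end{cor}

\begin{proof}
The family $Q_N(\alpha)$ is continuous. After a normalization of its position, it is determined by polynomial equations and inequalities in $\cos\alpha$ and the face normals, so it is piecewise analytic. The Schl\"afli formula \cite{Mi} gives
\[
\frac{d}{d\alpha}\vol Q_N(\alpha)=-\frac32\,\ell(\alpha).
\]
The function $\log(1-2\cos\alpha)$ is integrable on $(\pi/3,2\pi/5]$. Integrate the bound of Proposition \ref{prop:length} and apply Lemma \ref{lem:limit}.
\end{proof}

\subsection{Right-angled polyhedra}
The link of $o$ in $Q_N(2\pi/5)$ is a face of the icosahedral tiling of the sphere. Let $H$ be the full symmetry group of this tiling, acting on $\IH^3$ with fixed point $o$. It contains the reflections in the three walls. By the uniqueness in Andreev's theorem, every permutation of the walls is induced by an isometry of $Q_N(2\pi/5)$. So the stabilizer in $H$ of the link preserves the polyhedron, and
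\[
P_N=H\cdot Q_N(2\pi/5)
\]
is a union of twenty copies with disjoint interiors.

A face $F_v$ that meets a wall is orthogonal to it, and so continues into the next copy without bending. Thus $P_N$ is locally convex, and hence is a compact convex right-angled polyhedron. Its vertices come from the small triangles, so there are $20N^2$ of them. Each of the six axes of order five meets two opposite faces orthogonally. Such a face consists of five copies of a corner face, and is a regular right-angled pentagon. Opposite pentagons are disjoint, since they are orthogonal to the same line at different points.

\begin{prop}\label{prop:Rk}
For every integer $k\ge1$ there is a compact right-angled polyhedron $R^{(k)}$, whose number of vertices lies between $20k-30$ and $20k$, such that
\[
\vol R^{(k)}\ge\tfrac{25}{2}v_3k-C\log(1+k).
\]
If $k=N^2$, we may take $R^{(k)}=P_N$.
\end{prop}

\begin{proof}
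By Lagrange's theorem, $k=N_1^2+\dots+N_r^2$ with $r\le4$ and all $N_j\ge1$. All regular right-angled pentagons are isometric. Glue $P_{N_1},\dots,P_{N_r}$ in a chain along such pentagons, using two opposite ones in each middle piece. Each gluing produces a right-angled polyhedron and removes ten vertices. The volumes add, and Corollary \ref{cor:volQ} gives the estimate.
\end{proof}

\section{The triangulated manifolds}\label{sec:mfd}

Let $P$ be a compact right-angled polyhedron with $V$ vertices and $f=V/2+2$ faces. Call a vector of $(\Z/2)^d$ \emph{odd} or \emph{even} according to the sum of its coordinates.

\begin{defi}[odd colouring]
An \emph{odd colouring} of rank $d$ assigns an odd vector $\lambda(F)\in(\Z/2)^d$ to each face $F$ of $P$, so that adjacent faces receive different vectors and the vectors span $(\Z/2)^d$.
\end{defi}

Three distinct odd vectors are linearly independent. There are four odd vectors in $(\Z/2)^3$, so the four colour theorem \cite{AH} gives every $P$ an odd colouring of rank $3$. Following \cite{Ve,DJ}, put
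\[
M(P,\lambda)=P\times(\Z/2)^d\big/\!\sim,\qquad(x,g)\sim(x,g+\lambda(F))\ \text{ for }x\in F.
\]
Four copies of $P$ meet around each edge, and eight meet around each vertex. So $M(P,\lambda)$ is a closed connected hyperbolic manifold of volume $2^d\vol(P)$. It is oriented by giving opposite orientations to the even and the odd copies.

\begin{prop}\label{prop:tri}
The manifold $M(P,\lambda)$ has a triangulation with $5\cdot2^{d-3}V$ tetrahedra, and an integral fundamental cycle with the same number of simplices.

Suppose in addition that $\lambda$ is injective, and that the sums $\lambda(F)+\lambda(F')$ over the unordered pairs of adjacent faces are all different. Then the triangulation is a simplicial complex.
\end{prop}

\begin{proof}
The decomposition dual to the copies of $P$ is a cubulation. Its vertex set is $(\Z/2)^d$, and it has $2^{d-3}V$ cubes. Each cube has eight distinct vertices, and each edge joins an even vertex to an odd one.

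Divide each cube into five tetrahedra: one spanned by the four even vertices, and four spanned by an odd vertex and its three neighbours. Each square is cut along the diagonal joining its even vertices, so the subdivisions agree. The four vertices of each tetrahedron are distinct. A total order on $(\Z/2)^d$ therefore orders them compatibly with the gluings, and the signed sum of the ordered tetrahedra is an integral fundamental cycle.

Now assume the additional hypothesis. An edge of the cubulation joins $g$ to $g+\lambda(F)$. A diagonal joins an even vertex $g$ to $g+\lambda(F)+\lambda(F')$, where $F$ and $F'$ are adjacent. The difference of the endpoints determines $F$ in the first case, and the edge $F\cap F'$ in the second. So the 1-skeleton has no loops and no multiple edges.

The link of an odd vertex is the simplicial triangulation dual to $\partial P$. The link of an even vertex is obtained from it by dividing each triangle into four, and is also simplicial. Thus a simplex is determined by its edges at one vertex, and hence by its vertex set.
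\end{proof}

\begin{lem}\label{lem:colour}
If $d\le f$ and $2^{d-2}\ge16f$, then $P$ has an odd colouring of rank $d$ satisfying the additional hypothesis of Proposition \ref{prop:tri}.
\end{lem}

\begin{proof}
By planarity, the faces can be ordered so that each has at most five earlier neighbours. Colour them in this order. The colour of a face must differ from the earlier colours. It must also differ from every vector $\lambda(F')+g$, where $F'$ is an earlier neighbour and $g$ is a sum that has already occurred. Since $P$ has fewer than $3f$ edges, fewer than $16f$ vectors are forbidden. The new sums differ from one another, because the earlier colours are distinct.

At least $2^{d-2}$ odd vectors lie outside any proper subspace. So a choice is always possible, and the first $d$ colours can be chosen linearly independent.
\end{proof}

\section{Proof of Main Theorem \ref{mainthm}}\label{sec:proof}

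We first improve Theorem \ref{thm:vertex} for simplicial complexes.

\begin{lem}\label{lem:simp}
If a triangulation of a closed 3-manifold with $n$ tetrahedra is a simplicial complex, then
\[
\sum_{x\in X}\log(1+m_x)\ge\frac{\log2}{8}\sqrt n\log n.
\]
\end{lem}

\begin{proof}
Call a vertex \emph{light} if $m_x<n^{1/4}$, and \emph{heavy} otherwise. If there are at least $n^{3/4}/2$ light vertices, the sum is at least $\frac12n^{3/4}\log2$. This suffices, since $\log n\le4n^{1/4}$.

Suppose that there are fewer light vertices. A vertex $x$ meets $m_x/2+2\le m_x$ edges, so fewer than $n/2$ edges have a light endpoint. The Euler characteristic is zero, so there are $n+|X|$ edges in all. Hence more than $n/2$ edges join two heavy vertices. There are no multiple edges, so there are more than $\sqrt n$ heavy vertices. Each of them contributes at least $\frac14\log n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{mainthm}]
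We begin with the upper bounds. For $0<a\le1$, the functions $v_3n-a\log n$ and $v_3n-a\sqrt n\log n$ are increasing on $n\ge1$. So it is enough to consider a triangulation or cycle with exactly $n$ simplices. The upper bounds in (i) are then given by Theorem \ref{thm:vertex}. The upper bound in (ii) follows from that theorem and Lemma \ref{lem:simp}.

For the lower bounds in (i), put $k=\lfloor n/100\rfloor$. Give $R^{(k)}$ an odd colouring $\lambda$ of rank $3$, and let $M=M(R^{(k)},\lambda)$. By Propositions \ref{prop:Rk} and \ref{prop:tri}, both $c(M)$ and $\|M\|_{\Z}$ are at most $100k\le n$, and
\[
\vol(M)=8\vol R^{(k)}\ge100v_3k-C\log(1+k)\ge v_3n-C\log n.
\]

For the lower bound in (ii), choose $d$ with $8\sqrt n\le2^d<16\sqrt n$, and put
\[
k=\Big\lfloor\frac{n}{100\cdot2^{d-3}}\Big\rfloor.
\]
Then $\sqrt n/200-1\le k\le\sqrt n/100$. The number $f$ of faces of $R^{(k)}$ satisfies $10k-13\le f\le10k+2$. For large $n$ we therefore have $d\le f$ and
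\[
16f\le1.6\sqrt n+32\le2\sqrt n\le2^{d-2}.
\]
By Lemma \ref{lem:colour} and Proposition \ref{prop:tri}, there is a colouring $\lambda$ for which $M=M(R^{(k)},\lambda)$ is triangulated by a simplicial complex with at most $100\cdot2^{d-3}k\le n$ tetrahedra. Its volume is
\[
2^d\vol R^{(k)}\ge v_3\cdot100\cdot2^{d-3}k-C2^d\log(1+k)\ge v_3n-C\sqrt n\log n.\qedhere
\]
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:gap}]
Let $n$ be $c(M)$ or $\|M\|_{\Z}$. Theorem \ref{thm:vertex} gives
\[
n-\|M\|\ge\frac{\varepsilon_1}{4v_3}\log(1+4n).
\]
Since $n\ge\|M\|$, the first assertion follows. The same inequality shows that a bound on $c(M)-\|M\|$ is a bound on $c(M)$, and this leaves only finitely many manifolds.

Finally, let $M_N=M(P_N,\lambda)$, where $\lambda$ has rank $3$. Both $c(M_N)$ and $\|M_N\|_{\Z}$ lie between $\|M_N\|$ and $100N^2$. By Corollary \ref{cor:volQ}, $\|M_N\|\ge100N^2-C(1+\log N)$.
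\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:poly}]
Let $P$ have at most $V$ vertices, and let $\lambda$ be an odd colouring of rank $3$. Then $M(P,\lambda)$ has complexity at most $5V$. So $8\vol(P)\le5v_3V-a\log(5V)$ for large $V$, by Theorem \ref{mainthm}. The lower bound is Proposition \ref{prop:Rk} with $k=\lfloor V/20\rfloor$.
\end{proof}

\section{Appendix}

We describe the triangulations of the manifolds $M_N$ in Corollary \ref{cor:gap}. The polyhedron $P_N$ has twelve pentagonal faces and $10N^2-10$ hexagonal faces. In particular, $P_1$ is the right-angled dodecahedron. The triangulation of $M_N$ has $8$ vertices, $100N^2+8$ edges and $100N^2$ tetrahedra.

An edge of the cubulation lies in one tetrahedron of each cube around it. Its valence is therefore the number of sides of the dual face. A diagonal lies in three tetrahedra of each of two cubes. This gives the following table.
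\[
\begin{array}{|l|c|c|}\hline
\text{Type of edge}&\text{Number}&\text{Valence}\\\hline
\text{dual to a pentagon}&48&5\\\hline
\text{dual to a hexagon}&40N^2-40&6\\\hline
\text{diagonal of a square}&60N^2&6\\\hline
\end{array}
\]
Thus, if every tetrahedron is replaced by a regular ideal one, the cone angle is $2\pi$ at all but $48$ edges, for every $N$. By Corollary \ref{cor:gap}, these triangulations are within $O(\log N)$ tetrahedra of being minimal.

\end{document}
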